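\documentclass[11pt,leqno]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,a4wide,enumerate}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\br{\langle r\rangle}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\bf The Fife limit of FitzHugh--Nagumo spirals:\\
frequency selection, core and instability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the classical FitzHugh--Nagumo system in the plane, with fixed
kinetic parameters and a small recovery rate $\delta$. We construct an
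Archimedean spiral wave whose front and back converge, after rescaling, to two
copies of the steady spiral of forced mean curvature motion. Its frequency
obeys the $\delta^{2/3}$ law of Fife, with the constant predicted by Bernoff
and Karma. The result covers the whole excitable range, as well as oscillatory
and bistable kinetics. Front and back meet at a corner, which is resolved by a
nonlocal Allen--Cahn equation. We also prove that, unless the kinetics is
exactly symmetric, this core makes the wave unstable, with a real eigenvalue
of order one.
\end{abstract}

\paragraph{AMS Classification:} 35K57, 35B25, 35B36, 35B35, 53E10.

\paragraph{Keywords:} spirals, excitable media, FitzHugh--Nagumo system, mean
curvature motion, Fife scaling, Liouville theorem, instability.

\section{Introduction}

We study the FitzHugh--Nagumo system in $\R^2$,
\begin{equation}\label{fhn}
u_t=\Delta u+f(u)-v,\qquad v_t=\delta(u+a-\gamma v),\qquad f(u)=u-u^3,
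\end{equation}
where $a\in(-1,1)$ and $\gamma>0$ are fixed and $\delta>0$ is small. A
rotating wave is a solution of the form $(u,v)(r,\theta+\omega t)$ in polar
coordinates. Its profile solves
\begin{equation}\label{rot}
\omega u_\theta=\Delta u+f(u)-v,\qquad \omega v_\theta=\delta(u+a-\gamma v).
\end{equation}
One expects $u$ to be close to $\pm1$ except in two layers, the front and the
back, where it resembles $H(y)=\tanh(y/\sqrt2)$. Formal expansions predict
that, after rescaling, both layers move by the law $V_n=1+\kappa$ with one end
attached at the origin.

Forcadel, Imbert and Monneau \cite[Theorem 1.4]{FIM} constructed the steady
spiral $\theta=-\lambda t-\Phi(r)$ of this law. We use the following part of
their theorem. There are $\lambda\in[\frac14,\frac12]$ (numerically
$\lambda\simeq0.331$) and $k_0=-\Phi'\in C^1([0,+\infty))$ such that
\begin{equation}\label{bcf}
\frac1s\Big(\frac{s^2k_0}{\sqrt{1+s^2k_0^2}}\Big)'
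+\frac{\lambda s}{\sqrt{1+s^2k_0^2}}=1,\qquad
\lambda\le k_0\le\frac12,\qquad k_0(+\infty)=\lambda .
\end{equation}
Our aim is to derive this spiral from \eqref{fhn}, and to describe what
happens at the point where it is attached.

\subsection{Main results}

We set
\begin{equation}\label{eps}
\e=\Big(\frac{3\pi(1-a^2)}{2\sqrt2\,\lambda}\,\delta\Big)^{1/3},
\qquad \beta=\frac\pi2(1-a).
\end{equation}
The symbol $o(\cdot)$ refers to the limit $\delta\to0$ and is uniform in
space.

\begin{theo}[Spiral waves in the Fife limit]\label{th:main}
Let $|a|<1$ and $\gamma>0$. For every small enough $\delta>0$, there are
$\omega>0$ and a smooth bounded solution $(u,v)$ of \eqref{rot} in $\R^2$ with
the following properties.
\begin{enumerate}[\upshape i)]
\item The frequency is $\omega=(\lambda+o(1))\e^2$, that is,
\[
\omega=(1+o(1))\,\lambda^{1/3}
\Big(\frac{3\pi(1-a^2)}{2\sqrt2}\Big)^{2/3}\delta^{2/3}.
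\]
\item There are two curves $\Gamma_j=\{\theta=\theta_j(r),\ r\ge0\}$, $j=1,2$,
such that
\[
\theta_j'(r)=-\e\Phi'(\e r)+o(\e),\qquad \theta_2-\theta_1=2\beta+o(\e),\qquad
|u-H(y)|\le o(1)+\frac{C}{1+r^4}.
\]
Here $y$ is the signed distance to $\Gamma_1\cup\Gamma_2$, positive in
$\{\theta_1(r)<\theta<\theta_2(r)\}$.
\item The wave is Archimedean. There are $k=(\lambda+o(1))\e$ and a smooth
function $\Theta$ such that, as $r\to+\infty$ with $\delta$ fixed,
\[
\Theta'(r)\to k,\qquad (u,v)(r,\Theta(r)+\cdot)\to(u_\infty,v_\infty)
\quad\mbox{in } C^2(\R/2\pi\mathbb Z),
\]
where $(u_\infty,v_\infty)(\omega t-kx_1)$ is a nonconstant periodic wave
train of \eqref{fhn}.
\end{enumerate}
\end{theo}

\begin{rem}
The excitable system is often written $U_t=\Delta U+U(1-U)(U-\alpha)-V$,
$V_t=\delta'(U-\gamma'V)$, with $0<\alpha<\frac12$, and with $\gamma'>0$ such
that $(0,0)$ is the only equilibrium. An affine change of variables gives
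\eqref{fhn}, with the rest state at
$u=-(1+\alpha)/\sqrt{3(1-\alpha+\alpha^2)}\in(-1,0)$. This is the only zero of
$u+a-\gamma f(u)$, so $a-1<0<a+1$. All these systems are therefore covered.
\end{rem}

The two curves meet with the angle $2\beta$, which differs from $\pi$ unless
$a=0$. The second result describes the wave near this corner. We write
$\bar u(r)$ for the mean of $u$ on the circle of radius $r$.

\begin{theo}[The core]\label{th:core}
Every sequence $\delta\to0$ has a subsequence along which the waves of
Theorem~\ref{th:main} converge locally uniformly to a solution $(u_*,v_*)$ of
\begin{equation}\label{core}
\Delta u+f(u)=v,\qquad \gamma v=\bar u+a\qquad\mbox{in }\R^2 .
\end{equation}
The function $u_*$ is even in $\theta$ and decreasing in $\theta\in(0,\pi)$.
Moreover $|u_*-H(y)|\le Ce^{-c\sqrt r}$, where $y$ is the signed distance to
the boundary of the sector $\{|\theta|<\beta\}$.
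\end{theo}

For the geometric law, the steady spiral is stable by the comparison
principle, see \cite{FIM}. The third result shows that this property is lost
in \eqref{fhn}, because of the core.

\begin{theo}[Instability]\label{th:inst}
Let $0<|a|<1$. There is $c>0$ such that, for every small enough $\delta$, the
linearization at the wave of Theorem~\ref{th:main},
\[
\Lambda w+\omega w_\theta=\Delta w+f'(u)w-\tilde w,\qquad
\Lambda\tilde w+\omega\tilde w_\theta=\delta(w-\gamma\tilde w),
\]
has a real eigenvalue $\Lambda\ge c$ with an eigenfunction in $L^2(\R^2)^2$.
\end{theo}

\begin{rem}
The growth rate is much larger than the frequency $\omega$. We make no claim
about uniqueness of the wave, nor about its stability when $a=0$.
\end{rem}

\subsection{Review of the literature}

The law $V_n=1+\kappa$ and its spiral were introduced by Burton, Cabrera and
Frank \cite{BCF} for crystal growth. Keener \cite{Kee} used such a law for
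fronts in excitable media. Fife \cite{Fife} proposed the scaling
$\omega\sim\delta^{2/3}$. Bernoff \cite{Ber} and Karma \cite{Kar} found that,
in this scaling, front and back are copies of the spiral of \cite{BCF}, and
they obtained the frequency; see \cite{MB} for higher order terms and
comparisons with simulations. Kessler, Levine and Reynolds \cite{KLR} studied
the core, in which $v$ is radial at leading order, and reported that it is
unstable. These works rely on formal expansions and computation. We know of no
earlier proof of their predictions for \eqref{fhn}.
\medskip

Spiral waves have been constructed for $\lambda$--$\omega$ systems
\cite{Gre,KH} and near a Hopf bifurcation \cite{Sch}. The general theory of
Sandstede and Scheel \cite{SS} takes existence as a hypothesis, and property
iii) above is their notion of an Archimedean spiral. The lack of existence
proofs in excitable media is pointed out by Li and Scheel \cite{LS}, who treat
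the geometric law outside a disc. Weakly excitable media form a different
regime, in which the excitability tends to zero with $\delta$ and the limiting
interface has a smooth tip. We refer to \cite{HK} for its formal theory and to
\cite{CGN} for spirals of the corresponding interface model. Here the
excitability is fixed, and no interface model is valid at the tip.
\medskip

The splitting of the error between an inner and an outer problem follows the
gluing constructions for the Allen--Cahn equation, see \cite{dPKW}. The
identity \eqref{SZ}, which gives both compactness of cores and instability, is
a variant of that of Sternberg and Zumbrun \cite{SZ}.

\subsection{Organization of the article}

In Section~\ref{s2} we solve \eqref{core}. We do not know whether its
solutions are nondegenerate, so we prove instead that the monotone ones have
odd degree. Section~\ref{s3} deals with a system for two curves near the
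steady spiral. In Section~\ref{s4} we glue layers along these curves to the
core, which gives i), ii) and Theorem~\ref{th:core}. Property iii) is deduced
from a Liouville result in Section~\ref{s5}, and Theorem~\ref{th:inst} is
proved in Section~\ref{s6}. The appendix collects standard facts about $H$.

\paragraph{Notation.}
We set $W(u)=(1-u^2)^2/4$, $\sigma=\int H'^2$, $\br=\sqrt{1+r^2}$ and
$\varphi_\tau=\varphi_\theta/r$. Note that $2W(H)=H'^2$ and
$f'(H)=-2+3\sqrt2H'$. ``Even'' and ``odd'' refer to $\theta\mapsto-\theta$.
We fix a smooth nondecreasing $\chi$, equal to $0$ on $(-\infty,1]$ and to $1$
on $[2,+\infty)$, and put $\chi_R=\chi(r/R)$. Without a subscript,
$\|\cdot\|$ is the sup norm. Finally
\[
Q_u(\varphi)=\int_{\R^2}|\nabla\varphi|^2-f'(u)\varphi^2 .
\]
If $\sum\zeta_i^2=1$, we have the localization formula
\begin{equation}\label{IMS}
Q_u(\varphi)=\sum_iQ_u(\zeta_i\varphi)-\sum_i\int|\nabla\zeta_i|^2\varphi^2 .
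\end{equation}

\section{Existence of a core}\label{s2}

In this section $a$ varies in an interval $[-a_0,a_0]$ with $a_0<1$, and
constants are uniform in $a$. Fix $t_0>0$ such that $4t_0<\beta<\pi-4t_0$. Let
$S$ be smooth, odd and nondecreasing, equal to $\sin$ on $[-t_0,t_0]$ and
constant on $[2t_0,+\infty)$. For $|b-\beta|\le t_0$ and $|\theta|\le\pi$, set
\[
U_b=\chi(r)\,H\big(rS(b-|\theta|)\big).
\]
Since $H$ and $S$ are odd,
\begin{equation}\label{Ub}
\Delta U_b+f(U_b)=O(e^{-cr}),\qquad
\bar U_b+a=\tfrac2\pi(b-\beta)+O(e^{-cr}).
\end{equation}
We write \eqref{core} as
$F_0(u):=\Delta u+f(u)-(\bar u+a)/\gamma=0$. Let $X$ be the space of even
$C^1$ functions with finite norm $\|\br^4\psi\|+\|\br^4\nabla\psi\|$, and
\[
\cK_a=\{\psi\in X:\ u=U_\beta+\psi\mbox{ satisfies }F_0(u)=0,\mbox{ and }
u_\theta\le0\mbox{ for }0<\theta<\pi\}.
\]
We call such a $u$ a \emph{monotone core}. The equation $F_0(U_\beta+\psi)=0$
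is equivalent to $\psi=T_a\psi$, for a compact map $T_a$ defined in
\eqref{Ta} below.

\begin{pro}[Monotone cores]\label{pro:core}
The set $\cK_a$ is nonempty and compact, and its elements are
$O(e^{-c\sqrt r})$. If $\cO$ is a small enough open neighbourhood of $\cK_a$,
then $T_a$ has no other fixed point in $\overline\cO$, and
$\deg(I-T_a,\cO,0)$ is odd.
\end{pro}

\subsection{A fixed point formulation}

We denote by $(\cdot,\cdot)$ and $|\cdot|_2$ the scalar product and the norm
of $L^2(r\,d\theta)$ on the half circle $0<\theta<\pi$ of radius $r$.

\begin{lem}[Even perturbations]\label{lem:even}
There is a smooth radial $M\ge0$ with compact support such that, for every
even $g$ with $\|\br^8g\|<\infty$, the equation
\[
-\Delta\psi-f'(U_\beta)\psi+\bar\psi/\gamma+M\psi=g
\]
has a unique solution $\psi=G_ag\in X$. Its $C^{1,1/2}$ norm on a unit disc at
distance $r$ from the origin is at most $C\br^{-5}\|\br^8g\|$.
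\end{lem}

\begin{proof}
On a large half circle we have $U_\beta=H(y)+O(r^{-2})$ with
$y=r(\beta-\theta)$. Write an even function as $\varphi=hH'+\varphi^\perp$, as
in Lemma~\ref{lem:gap}. Integrating this relation gives
$h^2/r\le C(r\bar\varphi^2+|\varphi^\perp|_2^2)$. Hence, for large $r$,
\[
|\varphi_\tau|_2^2-(f'(U_\beta)\varphi,\varphi)+|\bar\varphi|_2^2/\gamma
\ge\frac cr|\varphi|_2^2 .
\]
We can therefore choose $M$ such that the quadratic form of the operator is at
least $\int(c\br^{-1}+31\br^{-2})\varphi^2$ on even functions. Solve the
Dirichlet problem in a large disc and test with $m^2\psi$, where
$m=\br^{11/2}$. Multiplication by $m$ commutes with the circular mean, and
$|\nabla m|^2\le31m^2\br^{-2}$. We get
$\int\br^{10}\psi^2\le C\int\br^{12}g^2$, and the same bound holds for
$\bar\psi$. We let the disc grow and apply interior $H^2$ and then $W^{2,p}$
estimates. Uniqueness follows from the positivity of the form.
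\end{proof}

We define
\begin{equation}\label{Ta}
T_a\psi=G_a\big(F_0(U_\beta)+M\psi-3U_\beta\psi^2-\psi^3\big).
\end{equation}
By the estimate of the lemma, $(a,\psi)\mapsto T_a\psi$ sends bounded sets to
relatively compact subsets of $X$. By uniqueness, it is continuous.

\subsection{A priori estimates}

Let $u$ be a monotone core and $v=(\bar u+a)/\gamma$. If $\|u\|>1$, the
maximum of $|u|$ is attained, and $\|u\|^3-\|u\|\le(\|u\|+1)/\gamma$. Thus
$u$, $v$ and all their derivatives are bounded by uniform constants. By
monotonicity,
\begin{equation}\label{tan}
|u_\tau|_2^2\le\|\nabla u\|\int_0^\pi|u_\theta|\,d\theta\le C .
\end{equation}
Since $v$ is radial, $w=-u_\theta$ solves $\Delta w+f'(u)w=0$. It is thus
positive in $\{x_2>0\}$, and
\begin{equation}\label{gs}
Q_u(\varphi)=\int w^2|\nabla(\varphi/w)|^2\ge0
\quad\mbox{for }\varphi\in C_c^1(\{x_2>0\}).
\end{equation}
We measure the distance to a pair of radial layers by
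\[
\mathrm{def}_u(r)=\min_{|b-\beta|\le t_0}
\Big\{|b-\beta|+\sup_{\partial B_r}\big(|u-U_b|+|u_r|\big)\Big\}.
\]
This is a continuous function of $r>0$, which tends to $0$ at infinity.

\begin{lem}[Decay]\label{lem:decay}
There are $\eta,R_0>0$ such that, if $u$ is a monotone core and
$\mathrm{def}_u\le\eta$ on $[R,+\infty)$ with $R\ge R_0$, then
\[
|u-U_\beta|+|\nabla(u-U_\beta)|\le Ce^{-c\sqrt r}\quad\mbox{for }r\ge2R,
\]
with $C$ and $c$ independent of $R$.
\end{lem}

\begin{proof}
We take $\eta$ small and $R_0\ge1/\eta$. In Steps 1--3 we omit remainders
$O(e^{-cr})$.

\paragraph{Step 1: modulation.}
For $0<\theta<\pi$ let $Z=r^{-1}\partial_bU_b=-(U_b)_\tau$ and
$y=r(b-\theta)$. Then $|Z-H'(y)|_2\le Cr^{-2}$. With $\partial_r$ taken at
fixed $b$,
\[
|Z|+r|\partial_rZ|+r^{-1}|\partial_bZ|+r|\partial_rU_b|\le Ce^{-c|y|},
\qquad(\partial_rU_b,Z)=0,
\]
the last relation being due to parity in $y$. By the implicit function
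theorem, for $r\ge R$ there is a smooth $b(r)$ such that
\[
u=U_{b(r)}+\phi,\qquad(\phi,Z)=0,\qquad|\phi|+|b-\beta|\le C\eta .
\]
Put $\alpha=rb'$, so that $u_r=\partial_rU_b+\alpha Z+\phi_r$. Differentiating
the orthogonality relation gives $(\phi_r,Z)=-(\phi,\partial_rZ+b'\partial_bZ)$.
Hence
\begin{equation}\label{urZ}
(u_r,Z)=(\sigma+O(\eta))\alpha+O\big(\min(\eta,|\phi|_2)/r\big).
\end{equation}
In particular $|\alpha|\le C\eta$. Set
\[
\cE(r)=|\phi|_2^2+|\nabla\phi|_2^2+\alpha^2+rv^2 .
\]
By \eqref{Ub},
\begin{equation}\label{vb}
\gamma v=\bar\phi+\tfrac2\pi(b-\beta),\qquad\mbox{so that}\qquad
r(b-\beta)^2\le C\cE .
\end{equation}

\paragraph{Step 2: the remainder.}
The function $\phi$ solves
\[
\Delta\phi+f'(U_b)\phi+O(\phi^2)
=v-(rb''+3b')Z-2\alpha\,\partial_rZ-\alpha^2r^{-1}\partial_bZ .
\]
Multiplying by $\phi$ and using Lemma~\ref{lem:gap}, we get
\begin{equation}\label{I1}
\frac d{dr}(\phi,\phi_r)\ge
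c\big(|\phi|_2^2+|\nabla\phi|_2^2\big)+\pi rv\bar\phi-C\eta\,\cE .
\end{equation}

\paragraph{Step 3: the angle.}
Let $\zeta\in C_c^\infty(0,\pi)$ be equal to $1$ on
$[\beta-3t_0,\beta+3t_0]$, and $\cT=-r(u_r,\zeta u_\tau)$. Multiplying
\eqref{core} by $\zeta u_\theta$ gives
\[
\cT'=rv\int_0^\pi\zeta'u\,d\theta
+\big(\zeta',\tfrac12u_r^2-\tfrac12u_\tau^2+W(u)\big)=2rv+O(\cE),
\]
because $u=\pm1+\phi$ on the support of $\zeta'$. Next,
$\cT/r=(u_r,Z)-(u_r,\zeta\phi_\tau)$, and the last term is at most
$C|\phi_\tau|_2(r^{-1}+|\alpha|+|\phi_r|_2)$. Using \eqref{urZ},
$|\alpha|\le C\eta$ and \eqref{tan}, we obtain
\[
b'\cT\ge\sigma\alpha^2-C\eta\,\cE,\qquad|\cT|\le Cr\sqrt{\cE}.
\]

\paragraph{Step 4: conclusion.}
Let $I=(\phi,\phi_r)+(b-\beta)\cT$. In $I'$, the terms $\pi rv\bar\phi$ and
$2rv(b-\beta)$ add up to $\pi\gamma rv^2$ by \eqref{vb}. Therefore
\[
I'\ge c\,\cE-Ce^{-cr},\qquad|I|\le C\sqrt r\,\cE+Ce^{-cr}.
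\]
As $u-U_\beta\in X$, we have $I(+\infty)=0$. Thus
$\mathcal Y(r)=\int_r^\infty\cE$ satisfies
$\mathcal Y\le-C\sqrt r\,\mathcal Y'+Ce^{-cr}$. Since $\cE\le Cr$, this gives
first $\mathcal Y(R)\le CR^{3/2}$ and then
$\mathcal Y(r)\le CR^{3/2}e^{-c(\sqrt r-\sqrt R)}$. Finally
$|u-U_\beta|_2^2\le Cr\cE+Ce^{-cr}$, and we conclude by interpolation with the
uniform $C^2$ bound.
\end{proof}

We need two identities. Multiplying \eqref{core} by $x\cdot\nabla u$ gives
\begin{equation}\label{poho}
\int_{B_r}2W(u)+\gamma v^2
=\frac r2\int_{\partial B_r}u_\tau^2-u_r^2+2W(u)+\gamma v^2 .
\end{equation}
Next let $m$ be a radial cut-off function, and $\nu=\nabla u/|\nabla u|$ where
$\nabla u\neq0$. Differentiate \eqref{core} and multiply by $m^2\nabla u$.
Since $\int m^2\nabla u\cdot\nabla v=\gamma\int m^2|\nabla v|^2$ and
$|D^2u|^2-|\nabla|\nabla u||^2=|\nabla u|^2|\nabla\nu|^2$, we get
\begin{equation}\label{SZ}
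Q_u(m|\nabla u|)=\int|\nabla u|^2|\nabla m|^2
-\int m^2\big(|\nabla u|^2|\nabla\nu|^2+\gamma|\nabla v|^2\big).
\end{equation}

\begin{lem}[Size of the core]\label{lem:size}
There is $R_1$ such that $\mathrm{def}_u\le\eta$ on $[R_1,+\infty)$ for every
monotone core with $|a|\le a_0$.
\end{lem}

\begin{proof}
Otherwise there is a sequence of monotone cores for which the least admissible
radius $R\ge R_0$ tends to infinity. We drop the index, assume that $a$
converges, and extract subsequences freely. We have $\mathrm{def}_u(R)=\eta$,
and we shall prove that $\mathrm{def}_u(R)\to0$.

\paragraph{Step 1: energy.}
By Lemma~\ref{lem:decay} and \eqref{poho},
\begin{equation}\label{up}
\int_{B_{2R}}2W(u)+\gamma v^2=4\sigma R+o(R).
\end{equation}
The right-hand side of \eqref{poho} is nonnegative. With \eqref{tan} and
\eqref{up}, this gives $\int_{B_{2R}}|\nabla u|^2\le CR$.

By \eqref{up}, $\int_{\varrho R}^{2R}v^2dr$ is bounded for each $\varrho>0$.
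As $v$ is uniformly Lipschitz, Fubini's theorem shows that
$v(\varrho R+\cdot)\to0$ locally uniformly for almost every
$\varrho\in(0,2)$. We claim that, for such $\varrho$,
\[
\liminf\mathsf e(\varrho)\ge2\sigma,\qquad\mbox{where}\quad
\mathsf e(\varrho)=\int_{\partial B_{\varrho R}}2W(u).
\]
We may assume that $\mathsf e(\varrho)$ is bounded. Then $|u|\to1$ on most of
the circle, and $\bar u+a\to0$. By monotonicity $u$ has a zero at an angle
$\beta+o(1)$. The translates of $u$ centred there converge to a solution of
$\Delta u+f(u)=0$, which is stable by \eqref{gs}. By Theorem~\ref{th:sym} it
is $H(e\cdot x)$. The integral of $2W$ of this function along any line through
the origin is at least $\sigma$. The lower half circle contributes the same
amount, and the claim follows.

By Fatou's lemma and \eqref{up}, $\mathsf e\to2\sigma$ in $L^1(0,2)$ and
$\int_{B_{2R}}v^2=o(R)$. Hence the integrals in $r$ of $v^2$ and of
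$\overline{W(u)}$ over unit intervals of $[R/4,2R]$ tend to $0$ uniformly.
These functions are Lipschitz, so they tend to $0$ uniformly on $[R/4,2R]$.

\paragraph{Step 2: local structure.}
Let $\Omega=\{R/2<r<3R/2\}$. Limits of translates of $u$ centred in $\Omega$
are bounded solutions of $\Delta u+f(u)=0$, so $|u|\le1+o(1)$ in $\Omega$. By
Step 1 and monotonicity, $u-\mathrm{sgn}(\beta-|\theta|)\to0$ uniformly in
$\Omega$ outside any fixed angular neighbourhood of $\pm\beta$. By
Theorem~\ref{th:sym}, every such limit is $\pm1$ or a translate of some
$H(e\cdot x)$. In particular $|\nabla u|\ge c$ in
$\Omega\cap\{|u|\le\frac12\}$.

\paragraph{Step 3: the layers are radial.}
In $\Omega$ we have $f'(u)<0$ in a fixed angular neighbourhood of the axis
$x_2=0$. So \eqref{gs} and \eqref{IMS}, with an angular partition, give
$Q_u(\varphi)\ge-CR^{-2}\int\varphi^2$ for $\varphi$ supported in $\Omega$.
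By \eqref{SZ},
\[
\int_{\{3R/4<r<5R/4\}}|\nabla u|^2|\nabla\nu|^2
\le CR^{-2}\int_\Omega|\nabla u|^2\le C/R .
\]
By the coarea formula, for some $|t|<\frac12$ the curvature of $\{u=t\}$
satisfies $\int\kappa^2\le C/R$ in this annulus. Start from the point $x_R$
where this curve meets the upper half of $\partial B_R$. Along an arc of
length $\vartheta R$, with $\vartheta$ small, the tangent turns by at most
$C\sqrt\vartheta$. By Step 2 the arc stays within $o(R)$ of the ray
$\theta=\beta$. So the tangent at $x_R$ makes an angle at most
$C\sqrt\vartheta+o(1)$ with this ray. As $\vartheta$ is arbitrary, the limit
of $u$ centred at $x_R$ depends only on the variable tangent to the circle.

Let $b\in(0,\pi)$ be the zero of $u(R,\cdot)$. Then $b-\beta\to0$.
Monotonicity and $|u|\le1+o(1)$ give $u-U_b\to0$ uniformly on $\partial B_R$.
Also $u_r\to0$ there, since at points far from the two zeros the limits of
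Step 2 are constant. Thus $\mathrm{def}_u(R)\to0$.
\end{proof}

\subsection{Computation of the degree}

\begin{proof}[Proof of Proposition~\ref{pro:core}]
Let $\cK=\{(a,\psi):|a|\le a_0,\ \psi\in\cK_a\}$. Lemmas~\ref{lem:decay} and
\ref{lem:size} give the decay, and show that $\cK$ is bounded. It is closed
and consists of fixed points, so it is compact.

\paragraph{Step 1: $\cK$ is open in the set of fixed points.}
Let $u_n$ be the solutions given by fixed points $(a_n,\psi_n)$ converging to
a point of $\cK$, and $w_n=-(u_n)_\theta$. For the limit $w$, the quotient
$w/x_2$ is positive up to the axis by Hopf's lemma. So $w_n>0$ in any given
upper half disc for large $n$. Outside a large half disc, $w_n>0$ where
$|u_n|\le0.9$, by the form of $U_\beta$, and $f'(u_n)<0$ elsewhere. Since
$w_n\ge-Cr^{-3}$, a negative infimum of $w_n$ in $\{x_2>0\}$ would be attained
at a point where $f'(u_n)<0$. This contradicts $\Delta w_n+f'(u_n)w_n=0$.

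Hence $\cK$ has a neighbourhood which contains no other fixed point. By
homotopy invariance, $\deg(I-T_a,\cO,0)$ does not depend on $a$.

\paragraph{Step 2: the case $a=0$.}
The involution $\psi\mapsto-\psi(-\,\cdot)$ commutes with $T_0$ and preserves
$\cK_0$. If $\psi\in\cK_0$ is invariant, then $\bar u=0$, so that
$\Delta u+f(u)=0$. Since $u-H(x_1)\to0$ at infinity, Theorem~\ref{th:sym}
gives $u=H(x_1)$. Conversely $\psi_0=H(x_1)-U_{\pi/2}$ belongs to $\cK_0$. If
$\varphi=T_0'(\psi_0)\varphi$, then
\[
0=Q_{H(x_1)}(\varphi)+\int\bar\varphi^2/\gamma\ge\int\varphi_{x_2}^2,
\]
so $\varphi=0$. Thus $\psi_0$ is an isolated fixed point of index $\pm1$.

The involution acts freely on a neighbourhood of the compact set
$\cK_0\setminus\{\psi_0\}$. There we approximate $T_0$ by a smooth equivariant
map of finite rank. As the action is free, we can perturb it equivariantly so
that its fixed points are nondegenerate. They come in pairs, so they
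contribute an even number to the degree. The degree is therefore odd, and in
particular $\cK_a\neq\emptyset$.
\end{proof}

\subsection{Odd perturbations}

From now on $a$ is fixed.

\begin{lem}[Sublinear solutions]\label{lem:odd}
If $\cO$ is small enough, there is $\iota\in(0,1)$ with the following
property. Let $u=U_\beta+\psi$ with $\psi\in\overline\cO$, and let $g$ be
bounded, odd and supported in $B_R$, $R\ge1$. Then
$-\Delta\varsigma-f'(u)\varsigma=g$ has a unique odd solution with
$\varsigma/\br\in L^2$, and
$|\varsigma|+|\nabla\varsigma|\le CR^3\|g\|\br^{1-\iota}$.
\end{lem}

\begin{proof}
We first prove that
\begin{equation}\label{hardy}
Q_u(\varphi)\ge c\int\br^{-2}\varphi^2
\quad\mbox{for }\varphi\in C_c^1(\{x_2>0\}).
\end{equation}
This property is open with respect to $\psi\in X$ and $\cK_a$ is compact, so
we may assume that $\psi\in\cK_a$.

Take $\zeta_1=\cos\vartheta$ and $\zeta_2=\sin\vartheta$, where
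$\vartheta\in[0,\frac\pi2]$ is smooth, depends only on $\theta$ for $r\ge2$,
and vanishes there for $\theta$ near $\beta$. We require $\zeta_1$ to be
supported in $\{r\ge1,\ |\theta-\beta|\le t_0\}$. In Cartesian coordinates
$(s,y)$ along the ray $\theta=\beta$, we have $u=H(y)+O(r^{-4})$ on this set.
The positivity of $-\partial_y^2-f'(H)$ and Hardy's inequality in $s$ give
\[
Q_u(\zeta_1\varphi)\ge\int\big(\tfrac14r^{-2}-Cr^{-4}\big)\zeta_1^2\varphi^2 .
\]
For large $r$ we have $f'(u)\le-1$ on the support of $\zeta_2$, and
$|\nabla\vartheta|^2\le C\zeta_2r^{-2}\le\frac12\zeta_2^2+Cr^{-4}$. By
\eqref{IMS}, there is a disc $B$ such that
\[
Q_u(\varphi)+C\int_B\varphi^2\ge c\int\br^{-2}\varphi^2 .
\]
Suppose that $Q_u(\varphi_n)\to0$ and $\int\br^{-2}\varphi_n^2=1$. By
\eqref{IMS} and \eqref{gs}, $\varphi_n$ is bounded in $H^1$ of every half
disc. It has a limit, which is not zero by the last inequality. By \eqref{gs}
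this limit is a multiple of $u_\theta$. But $\int\br^{-2}u_\theta^2=+\infty$,
which contradicts Fatou's lemma. This proves \eqref{hardy}.

Now solve the Dirichlet problem in large half discs and test with
$\br^{2\iota}\varsigma$, where $\iota^2<c/2$. We get
$\int\br^{2\iota-2}\varsigma^2\le C\int\br^{2\iota+2}g^2$. We pass to the
limit, reflect, and use interior estimates. Uniqueness follows from
\eqref{hardy} applied to $(1-\chi_n)\varsigma$ with $n\to\infty$.
\end{proof}

\section{A pair of interacting spirals}\label{s3}

For a curve $\Gamma_j=\{\theta=\theta_j(r)\}$ we set
\[
z_j=\frac{r^2\theta_j'}{\sqrt{1+r^2\theta_j'^2}},\qquad
q_j=\sqrt{r^2-z_j^2},\qquad\kappa_j=\frac{z_j'}r .
\]
Then $\kappa_j$ is the curvature, with the sign opposite to that of
\cite{FIM}, and $\omega q_j$ is the normal speed of the rotating curve. Let
\[
\mu=\sqrt{2+1/\gamma},\qquad E(y)=\frac{e^{-\mu|y|}}{2\gamma\mu},\qquad
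J=\frac{3\sqrt2}{2\pi\sigma}\,H'^2*E*H',\qquad J_0=\int J .
\]
The kernel $J$ is even, positive and exponentially decaying. Functions of $r$
are extended evenly, and we put
$\cJ d=J_0d+\chi(\e^{5/4}r)(J*d-J_0d)$. Given $p=(p_1,p_2)$, we consider
\begin{equation}\label{pair}
\kappa_j+\omega q_j=\frac{\lambda\e^3}\omega+(-1)^j(\cJ d+p_j),\qquad
d=\theta_2-\theta_1-2\beta,\qquad\theta_1(0)+\theta_2(0)=0 .
\end{equation}
For $p=0$, two copies of the rescaled steady spiral solve \eqref{pair} with
$\omega=\lambda\e^2$. With $s=\e r$ and $N=\sqrt{1+s^2k_0(s)^2}$, we set
\[
A=r/N^3,\qquad B=\lambda s^3k_0/N^3,\qquad\ell=\sqrt{1+A}.
\]

\begin{pro}[Front and back]\label{pro:pair}
There are $\eta_0,C>0$ such that, for small $\e$ and continuous $p$ with
$\|p\|\le\eta_0\e$, system \eqref{pair} has a solution
$(\omega,\theta_1,\theta_2)$ with $|\kappa_j|\le C\e$ and
\begin{equation}\label{pairest}
\e^{-1}|\omega-\lambda\e^2|+\|\theta_j'-\e k_0(\e\,\cdot)\|+\|d\|+\|\ell d'\|
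\le C\|p\| .
\end{equation}
If $p$ converges locally uniformly, then $\omega$ converges and $\theta_j$
converges in $C^2_{loc}(0,+\infty)$.
\end{pro}

The linearized operator is $\cA Y=r^{-1}(rAY)'-BY$. If $Y$ and $g=\cA Y$ are
bounded, then
\begin{equation}\label{Yint}
Y(r)=-\frac1{rA(r)}\int_r^\infty
\exp\Big(-\int_r^t\frac BA\Big)\,t\,g(t)\,dt,\qquad
\frac BA=\lambda\e^3r^2k_0 .
\end{equation}
All the functions below are bounded and continuous on $[0,+\infty)$.

\begin{lem}[The sum of the two curves]\label{lem:sum}
For every $g$ there is a unique pair $(Y,\nu)$, with $\nu\in\R$, such that
$\cA Y+\nu(s/N+1/\lambda)=g$. It satisfies $\|Y\|+|\nu|\le C\|g\|$.
\end{lem}

\begin{proof}
In the variable $s$ we have $\cA Y=(sm)^{-1}(ms^2N^{-3}Y)_s$, where
$m=\exp(-\lambda\int_0^st^2k_0)$. So $\nu$ must be the number for which
$\int_0^\infty sm\,(g-\nu(s/N+1/\lambda))\,ds=0$. We bound $Y$ by integrating
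from $0$ when $s\le1$, and from infinity when $s\ge1$, where
$\int_s^\infty tm\le m(s)/(\lambda^2s)$.
\end{proof}

\begin{lem}[The difference of the two curves]\label{lem:diff}
For small $\e$ and every $(g,h)$, the system $\cA Y=2\cJ D+g$, $D'=Y+h$ has a
unique bounded solution, and
$\|D\|+\|\ell Y\|\le C(\|g\|+\|\ell h\|)$.
\end{lem}

\begin{proof}
We consider more generally $\cJ_t=t\cJ+(1-t)J_0$ with $t\in[0,1]$.

\paragraph{Step 1: the estimate.}
Suppose that $\e\to0$, $\|g\|+\|\ell h\|\to0$ and $\|D\|+\|\ell Y\|=1$ along a
sequence. Choose points $r_n$ where $|D|+\ell|Y|\ge\frac14$. There are three
cases.

If $r_n$ is bounded, we integrate the first equation from $0$. Then $(D,Y)$
converges locally uniformly on $[0,+\infty)$, and the limit satisfies
$D'=Y=2J_0r^{-2}\int_0^r\varrho D(\varrho)\,d\varrho$. If $D(0)\ne0$, then
$|D|$ grows at least linearly. So $D(0)=0$, and $D=Y=0$ by Gronwall's lemma.
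This is a contradiction.

If $A(r_n)\to\infty$, put $r=r_n+\ell(r_n)x$ and
$\tilde Y=rAY/(r_n\ell(r_n))$. Note that $\ell(r_n)/r_n\to0$, and that $Y$ and
$D'$ tend to $0$ on $[r_n/2,2r_n]$. Locally uniformly in $x$, we get
$\tilde Y=\ell Y+o(1)$, $D_x=\tilde Y+o(1)$ and $\tilde Y_x=2J_0D+o(1)$. The
limit is a nonzero bounded solution of $D_{xx}=2J_0D$ on $\R$, which is
impossible.

If $r_n\to\infty$ and $A(r_n)\to A_\infty<\infty$, then $r_n\ge c\e^{-3/2}$
and $B(r_n)\to1/\lambda$. The functions $D(r_n+\cdot)$ converge locally
uniformly to a bounded distributional solution of
\[
A_\infty D''-D'/\lambda=2\big(tJ*D+(1-t)J_0D\big).
\]
The symbol of this equation is smooth and has no real zero. Indeed, as $J$ is
even, its imaginary part vanishes only at the origin, and $J_0>0$. So the
limit is $0$. Since $B/A\ge c/A(r_n)$ on $[r_n,+\infty)$, formula \eqref{Yint}
gives
\[
|Y(r_n)|\le C\int_0^\infty e^{-cx}(1+x)\,
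\big|2\cJ_tD+g\big|(r_n+A(r_n)x)\,dx\to0,
\]
again a contradiction.

\paragraph{Step 2: existence.}
By the method of continuity it suffices to take $t=0$. The homogeneous system
is then a Sturm--Liouville equation $(m_1D')'=m_2D$ with $m_1,m_2>0$. It has a
positive increasing solution with $Y$ bounded near $0$. It also has a positive
decreasing solution, for which $Y$ is given by \eqref{Yint} and is bounded
near infinity. Variation of constants gives a bounded solution when $g$ and
$h$ have compact support in $(0,+\infty)$. The general case follows by
truncating the data and using Step 1.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:pair}]
We look for $\omega=\e^2(\lambda+\nu)$, $d=\e D$ and
$\e z_j=s^2k_0/N+s^2Y_j/N^3$. Then
\[
\e q_j=\frac sN\Big(1-\frac{2s^2k_0}{N^2}Y_j-\frac{s^2}{N^4}Y_j^2\Big)^{1/2},
\qquad\frac{\theta_j'}\e=\frac{z_j}{sq_j}=k_0+Y_j+\mathcal Q_2(Y_j).
\]
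By \eqref{bcf}, system \eqref{pair} becomes
\begin{align*}
\cA Y_j+\nu(s/N+1/\lambda)-(-1)^j\cJ D&=(-1)^jp_j/\e+\mathcal Q_1(Y_j,\nu),\\
D'-(Y_2-Y_1)&=\mathcal Q_2(Y_2)-\mathcal Q_2(Y_1).
\end{align*}
Here $\mathcal Q_1$ and $\mathcal Q_2$ also depend on $s$. They are smooth
near $0$, uniformly in $s$, and vanish to second order at $0$. We use the norm
\[
|\nu|+\|Y_1+Y_2\|+\|\ell(Y_2-Y_1)\|+\|D\| .
\]
The left-hand side is uniformly invertible by Lemmas~\ref{lem:sum} and
\ref{lem:diff}. The difference $\mathcal Q_2(Y_2)-\mathcal Q_2(Y_1)$ contains
the factor $Y_2-Y_1$, which absorbs the weight $\ell$. The contraction
principle gives a unique solution in a small ball, and \eqref{pairest}. The
bound on $\kappa_j$ is read from \eqref{pair}. Continuous dependence follows
from uniqueness and Ascoli's theorem.
\end{proof}

\section{Existence of a rotating wave}\label{s4}

The second equation in \eqref{rot} means that $v=K(u+a)$, where
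$K\varphi=\delta\int_0^\infty e^{-\gamma\delta t}\varphi(r,\theta-\omega t)\,dt$.
So we have to solve
\[
F(u):=\Delta u-\omega u_\theta+f(u)-K(u+a)=0 .
\]
When $\omega$ is of order $\e^2$, the ratio $\delta/\omega$ is of order $\e$,
and an expansion of the periodized kernel gives
\begin{equation}\label{K}
K\varphi=\frac{\bar\varphi}\gamma+\frac\delta\omega\int_0^{2\pi}
\frac{\pi-\vartheta}{2\pi}\,\varphi(r,\theta-\vartheta)\,d\vartheta
+O\big(\e^2\,\overline{|\varphi|}\big).
\end{equation}
The integral is the primitive in $\theta$ of $\varphi-\bar\varphi$ with zero
mean. Let $\Xi$ be the $2\pi$-periodic function which is affine on
$[0,2\beta]$ and on $[2\beta,2\pi]$, with $\Xi(0)=-1$ and $\Xi(2\beta)=1$. We
fix a bounded $\cO$ as in Proposition~\ref{pro:core} and Lemma~\ref{lem:odd}.
To each $p$ we associate $(\omega,\theta_1,\theta_2)$ by
Proposition~\ref{pro:pair}, and the two-layer profile $V$ of \eqref{V} below.

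\begin{pro}[Gluing]\label{pro:glue}
For small $\delta$ there are $p$ with $\|p\|=o(\e)$, a function $\psi\in\cO$
with $\psi-T_a\psi\to0$ in $X$, and a smooth bounded solution of $F(u)=0$,
such that $u=V+\psi+o(1)$ in $\R^2$ and
\begin{equation}\label{far}
u=V-\frac\e{3\sqrt2}\,\Xi(\theta-\theta_1(r))+o(\e)\quad\mbox{for }r\ge1/\e .
\end{equation}
\end{pro}

We use three lengths,
\[
L=|\ln\e|^2,\qquad R=|\ln\e|^3,\qquad\rho=\e^{-1/10}.
\]
All estimates are uniform for $\|p\|\le\eta_0\e$. We take $\eta_0$ so small
that $\theta_j'$ is comparable to $\e$ and $\omega$ to $\e^2$. Then $q_j$ is
comparable to $\min(r,1/\e)$.

\subsection{The two layers}

Let $\cN_j=\{r>R/2,\ \mathrm{dist}(\cdot,\Gamma_j)<3L\}$. These sets are
disjoint, and normal coordinates are well defined in them. Indeed, consider a
disc of radius $10L$ centred at a point of $\Gamma_1$ with $r\ge R/3$. A
branch of $\theta-\theta_1(r)$ has gradient of size $1/q_1\le C/R$, so it is
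$o(1)$ in the disc. The disc therefore misses $\Gamma_2$, and meets $\Gamma_1$
only where this branch vanishes. Since $\theta_1$ is monotone, these points
lie on an arc of length $O(L)$, whose curvature is $O(\e)$. The same holds for
$\Gamma_2$.

Let $x_j(r)$ be the point of $\Gamma_j$ of radius $r$, $n_j(r)$ the unit
normal towards increasing $\theta$, and $y_j$ the corresponding signed
distance. Functions attached to $\Gamma_j$, such as $\kappa_j$, $q_j$ and
$p_j$, are extended to $\cN_j$ as constants along normals. Then
\begin{equation}\label{dist}
\Delta y_j=-\frac{\kappa_j}{1-\kappa_jy_j},\qquad\partial_\theta y_j=q_j .
\end{equation}
So each circle centred at $0$ meets $\cN_j$ in at most one arc, on which
\begin{equation}\label{thin}
\theta-\theta_j(r)=o(1),\qquad\int e^{-|y_j|/2}\,d\theta\le C/R .
\end{equation}

Whenever $H$ is evaluated at a normal coordinate, we replace it by
$\mathrm{sgn}+(1-\chi(|y|/L))(H-\mathrm{sgn})$ without changing notation. This
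causes errors smaller than any power of $\e$. Let $\Sigma=1$ in
$\{\theta_1<\theta<\theta_2\}$ and $\Sigma=-1$ elsewhere. We define
\begin{equation}\label{V}
V=(1-\chi_R)U_\beta+\chi_RV_0,\qquad
V_0=\begin{cases}(-1)^{j+1}H(y_j)&\mbox{in }\cN_j,\\ \Sigma&\mbox{elsewhere.}
\end{cases}
\end{equation}
Since $\theta_j=(-1)^j\beta+O(\e\br)$ and $\kappa_j=O(\e)$,
\begin{equation}\label{VU}
|V-U_\beta|\le C\e\br^2,\qquad\|V-U_\beta\|_{C^2(B_{8R})}\le C\e R^2 .
\end{equation}
By \eqref{dist}, for $r\ge2R$,
\begin{equation}\label{errV}
\Delta V-\omega V_\theta+f(V)
=\sum_j(-1)^j(\kappa_j+\omega q_j)H'(y_j)+O(\e^2).
\end{equation}
We also define the projection on the translation mode,
\[
\Pi_j\varphi(r)=\frac1\sigma\int\varphi\big(x_j(r)+y\,n_j(r)\big)H'(y)\,dy .
\]

\subsection{The effect of the slow variable}

Let $\cD\varphi=\omega\varphi_\theta-\Delta\varphi+2\varphi+\bar\varphi/\gamma$.
On bounded functions this operator has the inverse
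\begin{equation}\label{Dinv}
\cD^{-1}g=(\mu^2-\Delta)^{-1}\bar g+\int_0^\infty e^{-2t}
\big(e^{t\Delta}(g-\bar g)\big)(r,\theta-\omega t)\,dt,
\end{equation}
and $\|\cD^{-1}g\|+\|\nabla\cD^{-1}g\|\le C\|g\|$. We set
\[
\xi=-\cD^{-1}\big(\chi_RK(V+a)\big),\qquad\xi_j=\Pi_j\big(\xi H'(y_j)\big).
\]
The next lemma explains the right-hand side of \eqref{pair}.

\begin{lem}[Forcing of the layers]\label{lem:xi}
We have $\|\cD\xi\|+\|\xi\|+\|\nabla\xi\|\le C\e$, and
\begin{align}
\xi&=-\frac{\lambda\e^3}{3\sqrt2\,\omega}\,\Xi(\theta-\theta_1(r))
-\frac1{2\pi}E*H'*d+o(\e)&&\mbox{for }r\ge5R/2,\label{xi}\\
3\sqrt2\,\xi_j&=-(-1)^j\frac{\lambda\e^3}\omega-\cJ d+o(\e)
&&\mbox{for }r\ge3R.\label{xij}
\end{align}
\end{lem}

\begin{proof}
We treat the mean and the oscillating part separately.

\paragraph{Step 1: the mean of $V_0$.}
By Abel's inversion formula, the radial kernel
\[
G(x)=-\frac1{2\pi}\int_{|x|}^\infty\frac{H''(y)}{\sqrt{y^2-|x|^2}}\,dy
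\]
satisfies $\int G(s,y)\,ds=H'(y)/2$. Moreover $0\le G\le Ce^{-|x|}$. Near any
of its points, $\Gamma_j$ stays within $C\e s^2$ of its tangent, where $s$ is
the abscissa along the tangent. Hence, for $r\ge R$, the difference
$V_0-G*\Sigma$ is $O(\e e^{-|y_j|/2}+\e^2)$ in $\cN_j$ and $O(\e^2)$
elsewhere. By \eqref{thin} its circular mean is $o(\e)$. Convolution with $G$
commutes with the circular mean, and $\bar\Sigma=d/\pi-a$. Using
$|d'|\le C\e$ and $|x+x'|=r+x'\cdot x/r+O(|x'|^2/r)$, we get
\[
\bar V_0+a=\frac1{2\pi}H'*d+o(\e)\quad\mbox{for }r\ge R .
\]
With \eqref{Ub} and \eqref{K}, this proves the bounds on $\xi$. For $r\ge2R$
we have $\bar\xi'/r=o(\e)$, so
$\mu^2\bar\xi-\bar\xi''=-H'*d/(2\pi\gamma)+o(\e)$. By the maximum principle,
$\bar\xi=-E*H'*d/(2\pi)+o(\e)$ for $r\ge5R/2$.

\paragraph{Step 2: the oscillating part.}
For $r\ge2R$, the function $V(r,\theta_1(r)+\cdot)$ is $o(1)$-close in
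$L^1(0,2\pi)$ to the function equal to $1$ on $(0,2\beta)$ and to $-1$
elsewhere. For the latter, the integral in \eqref{K} has slope $1+a$ on
$(0,2\beta)$, so it equals $\frac\pi2(1-a^2)\Xi$. By \eqref{eps},
\[
KV-\frac{\bar V}\gamma
=\frac{\sqrt2\,\lambda\e^3}{3\omega}\,\Xi(\theta-\theta_1(r))+o(\e).
\]
The gradient of $\Xi(\theta-\theta_1(r))$ is $O(1/R)$, and $\omega\to0$. So
the integral in \eqref{Dinv} multiplies this function by $\frac12$, up to
$o(1)$. This proves \eqref{xi}.

\paragraph{Step 3: projection.}
In $\cN_j$ we have $\Xi(\theta-\theta_1(r))=(-1)^j+o(1)$. The point
$x_j(r)+yn_j(r)$ has radius $r-yz_j/r+O(y^2/r)$. If $r\ge\e^{-5/4}$, then
$z_j/r=1-o(1)$, and the second term of \eqref{xi} contributes $-J*d+o(\e)$ to
$3\sqrt2\,\xi_j$. If $3R\le r\le2\e^{-5/4}$, then $\ell\to\infty$ uniformly on
$[r/2,2r]$, so $d'=o(\e)$ there by \eqref{pairest}. In that case this
contribution and $-J*d$ both equal $-J_0d+o(\e)$. This gives \eqref{xij}.
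\end{proof}

\subsection{A linear estimate}

The linearization at a layer is degenerate in the direction $H'$. We remove
this degeneracy by setting
\[
\cB\phi=\chi_R\sum_j\big(3\sqrt2\,\phi-\Pi_j\phi\big)H'(y_j).
\]
The added term will be compensated by the choice $p_j=-\Pi_j\phi$.

\begin{lem}[The outer problem]\label{lem:outer}
For small $\e$ and bounded continuous $g$, the equation $(\cD-\cB)\phi=g$ has
a unique bounded solution, and $\|\phi\|+\|\nabla\phi\|\le C\|g\|$. If
moreover $g=O(1)$, $g=0$ in $B_{4R}$, $\bar g=o(1)$ and $\Pi_jg=o(1)$, then
$\Pi_j\phi=o(1)$.
\end{lem}

\begin{proof}
By \eqref{Dinv} and the method of continuity, the first assertion follows from
the bound $\|\phi\|\le C\|(\cD-\vartheta\cB)\phi\|$ for $\vartheta\in[0,1]$.
Suppose that it fails. Along a sequence $\e\to0$ we then have $\|\phi\|=1$,
$g=(\cD-\vartheta\cB)\phi\to0$, and $|\phi(x_n)|\ge\frac12$ at some points
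$x_n$. Taking circular means and using \eqref{thin}, we find
$(\mu^2-\Delta)\bar\phi=\bar g+O(1/R)$, so $\bar\phi\to0$.

The functions $\phi(r,\theta+\omega t)$ solve heat equations with bounded
right-hand sides. So their translates by $x_n$ converge locally uniformly in
$\R\times\R^2$. The rotating curves have curvature and normal speed $O(\e)$,
and $\nabla\chi_R\to0$. In suitable Cartesian coordinates $(s,y)$, the limit
is therefore a bounded entire solution of \eqref{model}, for some
$\vartheta\in[0,1]$. Here $\vartheta=0$ if $|x_n|\le R$ or if the distance
from $x_n$ to the curves tends to infinity. The limit vanishes by
Lemma~\ref{lem:liou}, a contradiction.

For the second assertion we take limits in the same way, at arbitrary points
$x_n\in\Gamma_j$. Again $\bar\phi\to0$. If $|x_n|\le3R$, the limit equation is
homogeneous and the limit vanishes. Otherwise we obtain \eqref{model} with
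$\vartheta=1$ and with a source term, the weak limit of $g$, which is
orthogonal to $H'(y)$ for almost every $(t,s)$. The projection
$h=\sigma^{-1}\int\phi H'dy$ of the limit is then a bounded entire solution of
$h_t=h_{ss}-h$. So $h=0$.
\end{proof}

\subsection{Gluing the layers to the core}

\begin{proof}[Proof of Proposition~\ref{pro:glue}]
Let $\mathcal C$ be the set of triples $(p,\phi,\varsigma)$, with $p$ and
$\phi$ continuous and $\varsigma\in C^1(\overline B_{2\rho})$ odd, such that
\[
\|p\|\le\eta_0\e,\qquad\|\phi\|\le C_0\e,\qquad
\|\varsigma\|_{C^1}\le\e R^6\rho^{1-\iota}.
\]
The constant $C_0$ is chosen below. This set is closed and convex for the norm
$\|p/\br\|+\|\phi/\br\|+\|\varsigma\|_{C^1}$. On $\mathcal C$, convergence of
$p$ and $\phi$ in this norm is locally uniform convergence. For
$\psi\in\overline\cO$ and $\zeta=1-\chi_\rho$ we set
\[
u=V+\xi+\phi+\psi+\zeta\varsigma
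\]
and
\begin{equation}\label{res}
\cR=F(u)-F_0(U_\beta+\psi)-\zeta\big(\Delta+f'(U_\beta+\psi)\big)\varsigma
+\cD\phi-\chi_R\sum_j\big(3\sqrt2\,\phi+p_j\big)H'(y_j).
\end{equation}
All derivatives of $\phi$, and the second derivatives of $\psi$ and
$\varsigma$, cancel in this expression. So $\cR$ is a continuous function.

\paragraph{Step 1: estimate of $\cR$.}
Let $u_1=V+\xi+\phi$. By \eqref{VU}, $|u_1-U_\beta|\le C\e\br^2$. Since
$\bar\varsigma=0$, the terms of $\cR$ that involve $\varsigma$ are
\[
2\nabla\zeta\cdot\nabla\varsigma+\varsigma\Delta\zeta
+O\big(\e\rho^2\|\varsigma\|_{C^1}+\|\varsigma\|^2\big)
=O\big(\e R^6\rho^{-\iota}+\e^2R^{12}\rho^3\big)=o(\e).
\]
Next,
\[
F(u_1+\psi)-F(u_1)-F_0(U_\beta+\psi)+F_0(U_\beta)=O(\e\br^{-2}),
\]
and, by \eqref{K},
\[
F(u_1)=F(V)-\cD(\xi+\phi)+3(1-V^2)(\xi+\phi)+O(\e^2).
\]
With \eqref{VU}, these relations give
\begin{equation}\label{Rin}
|\cR|\le C\e R^2\quad\mbox{in }B_{8R}.
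\end{equation}
For $r\ge4R$, we have $F_0(U_\beta)=o(\e)$, and $F(V)-\cD\xi$ is the left-hand
side of \eqref{errV}. By \eqref{pair} and \eqref{xij},
$(-1)^j(\kappa_j+\omega q_j)=p_j-3\sqrt2\,\xi_j+o(\e)$. Therefore
\begin{equation}\label{Rout}
\cR=3\sqrt2\sum_j(\xi-\xi_j)H'(y_j)+o(\e)\quad\mbox{for }r\ge4R .
\end{equation}
In particular $\|\chi_{4R}\cR\|\le C_1\e$ for small $\e$, with $C_1$
independent of $C_0$. The circular mean of $\chi_{4R}\cR$ is $o(\e)$ by
\eqref{thin}, and $\Pi_j(\chi_{4R}\cR)=o(\e)$ by the definition of $\xi_j$.

\paragraph{Step 2: the map.}
Let $g_e$ and $g_o$ be the even and odd parts of $(1-\chi_{4R})\cR$. We define
\begin{gather*}
\hat\psi=T_a\psi+G_ag_e,\qquad
-\big(\Delta+f'(U_\beta+\psi)\big)\hat\varsigma=g_o,\\
(\cD-\cB)\hat\phi=\chi_{4R}\cR,\qquad\hat p_j=-\Pi_j\hat\phi .
\end{gather*}
By \eqref{Rin} and Lemmas~\ref{lem:even} and \ref{lem:odd},
\[
\|G_ag_e\|_X\le C\e R^{10},\qquad
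\|\hat\varsigma\|_{C^1(\overline B_{2\rho})}\le C\e R^5\rho^{1-\iota}.
\]
By Lemma~\ref{lem:outer}, $\|\hat\phi\|\le CC_1\e$ and $\|\hat p\|=o(\e)$. We
choose $C_0=CC_1$. For small $\e$ we have thus defined a map from
$\overline\cO\times\mathcal C$ to $X\times\mathcal C$. Its image is relatively
compact, by Lemma~\ref{lem:even}, the gradient bound on $\hat\phi$, the
curvature bound on $\Gamma_j$ and interior estimates on $\hat\varsigma$. It is
continuous, by Proposition~\ref{pro:pair} and uniqueness in the three linear
problems.

\paragraph{Step 3: a fixed point.}
We use the fixed point index relative to the closed convex set
$X\times\mathcal C$, see \cite[Section 11]{Ama}. On $\partial\cO$ we have
$\|\psi-T_a\psi\|_X\ge c>0$. So the linear homotopy from our map to
$(T_a\psi,0,0,0)$ has no fixed point in $\partial\cO\times\mathcal C$. The
index is therefore $\deg(I-T_a,\cO,0)$, which is not zero. Hence there is a
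fixed point.

At this point $F_0(U_\beta+\psi)=-g_e$, and the last two terms of \eqref{res}
add up to $(\cD-\cB)\phi$. So \eqref{res} reads
$\cR=F(u)+g_e+g_o+\chi_{4R}\cR$, that is, $F(u)=0$. Since $K$ is an average of
rotations, elliptic regularity shows that $u$ is smooth.

Finally $\|p\|=o(\e)$, so that $d=o(\e)$ and $\omega=(\lambda+o(1))\e^2$ by
\eqref{pairest}. By \eqref{xi} and \eqref{Rout}, $\chi_{4R}\cR=o(\e)$, and so
$\phi=o(\e)$. Now \eqref{far} follows from \eqref{xi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main} i), ii) and of
Theorem~\ref{th:core}]
Items i) and ii) follow from Proposition~\ref{pro:glue} and \eqref{pairest}.
Since $T_a$ is compact, $\psi$ converges along a subsequence to a fixed point
$\psi_*\in\overline\cO$, which lies in $\cK_a$. Then $u\to u_*=U_\beta+\psi_*$
locally uniformly, and $v\to(\bar u_*+a)/\gamma$ by \eqref{K}. The properties
of $u_*$ were proved in Section~\ref{s2}.
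\end{proof}

\section{A Liouville result}\label{s5}

Let $u$ be given by Proposition~\ref{pro:glue}. On functions of
$(r,\theta+\omega t)$, the operator $K$ is a convolution in time with a kernel
of mass $1/\gamma$. By parabolic regularity, all space and time derivatives of
$u(r,\theta+\omega t)$ are bounded uniformly in $\e$. Fix $\e$, let
$r_n\to\infty$, and let $\vartheta_n-\theta_1(r_n)$ be bounded. A subsequence
of $u(r_n+x,\vartheta_n+\omega t)$ converges smoothly to a solution of
\[
U_t=U_{xx}+f(U)-K(U+a),\qquad(t,x)\in\R^2,
\]
with period $2\pi/\omega$ in $t$. We call $U$ a \emph{far-field limit}. In
this section bars denote time averages.

\begin{pro}[Liouville result]\label{pro:liou}
Let $\e$ be small and let $U$ be a far-field limit. Let $w$ be a smooth
solution of $w_t=w_{xx}+f'(U)w-Kw$ in $\R^2$, with period $2\pi/\omega$ in
$t$, such that
\[
[w]:=\sup_{x_0\in\R}\ \min_{g\in\R}\ \sup_{t\in\R,\ |x-x_0|\le1}|w-gU_t|<\infty .
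\]
Then $w$ is a constant multiple of $U_t$.
\end{pro}

\begin{proof}
We first describe $U$, and then argue by contradiction.

\paragraph{Step 1: structure of $U$.}
The functions $(\theta_j(r_n+x)-\vartheta_n)/\omega$ converge, along a
subsequence, to Lipschitz functions. By \eqref{pairest} their inverses
$X_j(t)$ satisfy $X_j'=\e+o(\e)$. The normals $n_j$ become radial at infinity,
so the coordinate $y_j$ converges to $y=X_j(t)-x$. By \eqref{far},
\begin{equation}\label{Ufar}
U=(-1)^{j+1}\Big(H(y)+\frac\e{3\sqrt2}\Big)+o(\e)\quad\mbox{for }|y|<3L .
\end{equation}
Outside these two layers and their translates by periods, $U^2=1+O(\e)$. We
read $H'(y)$ as $0$ there. By \eqref{far} again, for fixed $t'\in(0,1]$,
\[
U(t+t',x)-U(t,x)=(-1)^{j+1}\e t'H'(y)+o(\e).
\]
Since $U_t$ solves the linearized equation, $\|U_{tt}\|\le C\|U_t\|$. Taking
$t'$ small, we get first $\|U_t\|\le C\e$ and then
\begin{equation}\label{Ut}
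U_t=(-1)^{j+1}\e H'(y)+o(\e).
\end{equation}

If $[w]=0$, then $w=gU_t$ with $g$ locally constant, and we are done. Suppose
that $[w]=1$ along a sequence $\e\to0$. We translate in $x$ and subtract a
multiple of $U_t$, so that the minimum for $x_0=0$ is at least $\frac12$ and
is attained at $g=0$. By \eqref{Ut}, the optimal constants for $x_0$ and
$x_0+1$ differ by at most $C/\e$. Hence $|w|\le C(1+|x|)$. Below, $o(\cdot)$
is uniform in $t$ and locally uniform in $x$. The tails of all convolutions
are controlled by this linear bound.

\paragraph{Step 2: the nonlocal term.}
Averaging the equation in time gives $\bar w/\gamma=3E*\overline{(1-U^2)w}$.
We have $\overline{|1-U^2|}\le C\e$, so $|Kw|\le C\e(1+|x|)$ by \eqref{K}.
Define $h_j$ by
\[
h_j(X_j(t))=\frac{(-1)^{j+1}}\sigma\int w(t,x)H'(X_j(t)-x)\,dx .
\]
Applying Lemma~\ref{lem:liou} ii) to limits of time translates of $w$, we find
\begin{equation}\label{wh}
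w=(-1)^{j+1}h_j(X_j(t))H'(y)+o(1).
\end{equation}
In particular $\overline{|w|}=o(1)$. We compute $\overline{(1-U^2)w}$ with
$X_j(t)$ as the variable of integration, and use \eqref{K} and
$\omega/\e=\lambda\e+o(\e)$. This gives
\begin{equation}\label{Kw}
Kw=\frac{3\sqrt2\,\lambda\e}{2\pi}\,E*H'^2*(h_1-h_2)+o(\e).
\end{equation}

\paragraph{Step 3: the limit system.}
By \eqref{Ufar}, $H'''+f'(U)H'=(-\sqrt2\,\e H+o(\e))H'=\e H''+o(\e)H'$.
Therefore
\[
\frac d{dt}\int wH'\,dx=2\e\int wH''\,dx-\int(Kw)H'\,dx+o(\e).
\]
The first integral on the right is $o(1)$, by \eqref{wh} and parity. With
\eqref{Kw} we get
\[
h_j'=(-1)^j\lambda\,J*(h_1-h_2)+o(1).
\]
So $h_1$ and $h_2$ converge locally uniformly along a subsequence, and the
limits grow at most linearly. Their difference $D$ solves $D'=-2\lambda J*D$.
As in Lemma~\ref{lem:diff}, the symbol has no real zero, so $D=0$. Both limits
are then equal to the same constant $h$. By \eqref{Ut} and \eqref{wh},
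$w-hU_t/\e\to0$ uniformly for $|x|\le1$. This contradicts the normalization.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main} iii)]
We apply Proposition~\ref{pro:liou} to the bounded solution $w=U_x$. It shows
that every far-field limit has the form $U=P(\omega t-kx)$, where
\begin{equation}\label{wt}
k^2P''-\omega P'+f(P)-K(P+a)=0 .
\end{equation}
By \eqref{Ufar}, $P$ is not constant and $\omega/k=\e+o(\e)$. By \eqref{Ufar}
and \eqref{Ut}, for large $r$ the function $u(r,\cdot)$ has exactly one zero
$\Theta(r)$ in $\{|y_1|\le1\}$, and this zero is simple. So $\Theta$ is
smooth. The curve
\[
r\mapsto\big(u(r,\Theta(r)+\cdot),\Theta'(r)\big)\in
C^2(\R/2\pi\mathbb Z)\times\R
\]
has a compact connected limit set as $r\to\infty$. This set consists of
solutions $(P,k)$ of \eqref{wt} with $P(0)=0<P'(0)$.

If it is not a single point, it has a point $(P,k)$ which is not isolated.
Normalized differences then converge to a pair $(\dot P,\dot k)\ne0$ which
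solves the linearization of \eqref{wt}, with $\dot P(0)=0$. The function
\[
w=\dot P(\omega t-kx)-\dot k\,x\,P'(\omega t-kx)
\]
satisfies the hypotheses of Proposition~\ref{pro:liou}. Hence $\dot k=0$ and
$\dot P$ is a multiple of $P'$. As $\dot P(0)=0$, we get $\dot P=0$, a
contradiction. So the curve converges, and the convergence of $v=K(u+a)$
follows.
\end{proof}

\section{Instability}\label{s6}

\begin{lem}[Instability of the core with frozen $v$]\label{lem:neg}
If $a\ne0$ and $u_*$ is a monotone core, then the supremum $\Lambda_*$ of the
spectrum of $\Delta+f'(u_*)$ in $L^2(\R^2)$ is positive.
\end{lem}

\begin{proof}
Suppose that $Q_{u_*}\ge0$, and apply \eqref{SZ} with $m=1-\chi_n$. Since
$\int_{B_{2n}}|\nabla u_*|^2\le Cn$, letting $n\to\infty$ gives
$\nabla v_*=0$. As $v_*$ tends to $0$ at infinity, it vanishes. Then $u_*$ is
a stable solution of $\Delta u+f(u)=0$, and it is one-dimensional by
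Theorem~\ref{th:sym}. This forces $\beta=\pi/2$, that is, $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:inst}]
It suffices to consider a sequence $\delta\to0$ along which $u\to u_*$, and to
find real eigenvalues converging to $\Lambda_*$.

We apply \eqref{IMS} with a partition by discs of a large fixed radius. By
Theorem~\ref{th:main} ii) and $\kappa_j=O(\e)$, on each such disc far enough
from the origin, $u$ is close to $\pm1$ or to a translate of some
$H(e\cdot x)$. Hence there is a smooth $m\ge0$ with compact support such that,
for small $\delta$,
\[
Q_u(\varphi)+\int m^2\varphi^2\ge-\frac{\Lambda_*}4\int\varphi^2 .
\]
The same inequality holds for $u_*$. For real $\Lambda\ge\Lambda_*/2$ let
\[
\mathcal L_\delta(\Lambda)=\Lambda+\omega\partial_\theta-\Delta-f'(u)+m^2
+\delta(\Lambda+\gamma\delta+\omega\partial_\theta)^{-1},
\]
and $\mathcal L_0(\Lambda)=\Lambda-\Delta-f'(u_*)+m^2$. The operator
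$\partial_\theta$ is skew-adjoint and commutes with $\Delta$, and the last
term of $\mathcal L_\delta$ has norm $O(\delta)$. So
$\mathcal L_\delta(\Lambda)$ is invertible, and its inverse is bounded from
$L^2$ to $H^2$ uniformly in $\delta$. By weak convergence and Rellich's
theorem, the compact operators
$\mathcal S_\delta(\Lambda)=m\,\mathcal L_\delta(\Lambda)^{-1}m$ converge in
norm to $\mathcal S_0(\Lambda)$, locally uniformly in $\Lambda$.

The operator $\mathcal S_0(\Lambda)$ is self-adjoint, and its integral kernel
is positive on $\{m>0\}^2$. So its largest eigenvalue is simple. By the
variational characterization of $\Lambda_*$, this eigenvalue is larger than
$1$ for $\Lambda<\Lambda_*$ and smaller than $1$ for $\Lambda>\Lambda_*$. For
small $\delta$, the real operator $\mathcal S_\delta(\Lambda)$ has exactly one
eigenvalue near it, which is real and continuous in $\Lambda$. It equals $1$
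for some $\Lambda=\Lambda_*+o(1)$. If $g$ is the eigenvector, then
$w=\mathcal L_\delta(\Lambda)^{-1}mg$ satisfies
$(\mathcal L_\delta(\Lambda)-m^2)w=0$. Together with
$\tilde w=\delta(\Lambda+\gamma\delta+\omega\partial_\theta)^{-1}w$, it is the
required eigenfunction.
\end{proof}

\appendix
\section{Appendix}

\subsection{One-dimensional symmetry}

\begin{theo}[\cite{GG,FSV} and \cite{BHM}]\label{th:sym}
Let $u$ be a bounded solution of $\Delta u+f(u)=0$ in $\R^2$.
\begin{enumerate}[\upshape i)]
\item If $u$ is stable, that is, $Q_u\ge0$ on $C_c^1(\R^2)$, then $u=\pm1$ or
$u=H(e\cdot x+c)$ with $|e|=1$ and $c\in\R$.
\item If $u\to\pm1$ as $x_1\to\pm\infty$ uniformly in $x_2$, then
$u=H(x_1+c)$.
\end{enumerate}
\end{theo}

\subsection{The linearized operator at a layer}

The operator $-\partial_y^2-f'(H)$ in $L^2(\R)$ has the simple eigenvalue $0$,
with eigenfunction $H'$. The rest of its spectrum lies in $[\frac32,+\infty)$.

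\begin{lem}[Spectral gap on an interval]\label{lem:gap}
Let $I\supset[-n,n]$ be an interval, with $n$ large. Write
$\varphi\in H^1(I)$ as $hH'+\varphi^\perp$, with $\int_I\varphi^\perp H'=0$.
Then
\[
\int_I\varphi'^2-f'(H)\varphi^2\ge c\|\varphi^\perp\|_{H^1(I)}^2-Ce^{-n}h^2 .
\]
\end{lem}

\begin{proof}
For $\varphi^\perp$, localize as in \eqref{IMS} with a partition that varies
on $n/2\le|y|\le n$. Use the gap on $\R$ for the inner part, and $f'(H)\le-1$
for the outer part. After an integration by parts, the terms containing $h$
are boundary terms with the factor $H''=O(e^{-\sqrt2n})$.
\end{proof}

\begin{lem}[Entire solutions]\label{lem:liou}
\
\begin{enumerate}[\upshape i)]
\item Let $\vartheta\in[0,1]$. Every bounded solution in $\R\times\R^2$ of
\begin{equation}\label{model}
\phi_t=\phi_{ss}+\phi_{yy}-2\phi
+\vartheta H'(y)\Big(3\sqrt2\,\phi-\frac1\sigma\int\phi H'\,dy\Big)
\end{equation}
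vanishes.
\item Let $|w|\le C(1+|y|)$ in $\R\times\R$. If $w_t=w_{yy}-2w$, then $w=0$.
If $w_t=w_{yy}+f'(H)w$, then $w$ is a constant multiple of $H'$.
\end{enumerate}
\end{lem}

\begin{proof}
Duhamel's formula for $\partial_t-\Delta+2$, started at $t=-\infty$, settles
the equation $w_t=w_{yy}-2w$. In the other cases it shows that the solution is
$O(e^{-|y|})$. In i), the operator acting in $y$ is a convex combination of
two negative definite self-adjoint operators. So $e=\int\phi^2dy$ is bounded
and satisfies $e_t\le e_{ss}-ce$, whence $e=0$. In ii), $\int wH'dy$ is
constant in time, and the same argument applies to the part of $w$ orthogonal
to $H'$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Ama} H. Amann, Fixed point equations and nonlinear eigenvalue
problems in ordered Banach spaces, SIAM Rev. 18 (1976), 620--709.

\bibitem{BHM} H. Berestycki, F. Hamel, R. Monneau, One-dimensional symmetry of
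bounded entire solutions of some elliptic equations, Duke Math. J. 103 (2000),
375--396.

\bibitem{Ber} A. J. Bernoff, Spiral wave solutions for reaction-diffusion
equations in a fast reaction/slow diffusion limit, Physica D 53 (1991),
125--150.

\bibitem{BCF} W. K. Burton, N. Cabrera, F. C. Frank, The growth of crystals
and the equilibrium structure of their surfaces, Philos. Trans. Roy. Soc.
London A 243 (1951), 299--358.

\bibitem{CGN} Y.-Y. Chen, J.-S. Guo, H. Ninomiya, Existence and uniqueness of
rigidly rotating spiral waves by a wave front interaction model, Physica D 241
(2012), 1758--1766.

\bibitem{dPKW} M. del Pino, M. Kowalczyk, J. Wei, On De Giorgi's conjecture in
dimension $N\ge9$, Ann. of Math. 174 (2011), 1485--1569.

\bibitem{FSV} A. Farina, B. Sciunzi, E. Valdinoci, Bernstein and De Giorgi
type problems: new results via a geometric approach, Ann. Sc. Norm. Super.
Pisa Cl. Sci. (5) 7 (2008), 741--791.

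\bibitem{Fife} P. C. Fife, Understanding the patterns in the BZ reagent,
J. Stat. Phys. 39 (1985), 687--703.

\bibitem{FIM} N. Forcadel, C. Imbert, R. Monneau, Steady state and long time
convergence of spirals moving by forced mean curvature motion,
arXiv:1404.2002.

\bibitem{GG} N. Ghoussoub, C. Gui, On a conjecture of De Giorgi and some
related problems, Math. Ann. 311 (1998), 481--491.

\bibitem{Gre} J. M. Greenberg, Spiral waves for $\lambda$--$\omega$ systems,
SIAM J. Appl. Math. 39 (1980), 301--309.

\bibitem{HK} V. Hakim, A. Karma, Theory of spiral wave dynamics in weakly
excitable media: asymptotic reduction to a kinematic model and applications,
Phys. Rev. E 60 (1999), 5073--5105.

\bibitem{Kar} A. Karma, Scaling regime of spiral wave propagation in
single-diffusive media, Phys. Rev. Lett. 68 (1992), 397--400.

\bibitem{Kee} J. P. Keener, A geometrical theory for spiral waves in excitable
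media, SIAM J. Appl. Math. 46 (1986), 1039--1056.

\bibitem{KLR} D. A. Kessler, H. Levine, W. N. Reynolds, Theory of the spiral
core in excitable media, Physica D 70 (1994), 115--139.

\bibitem{KH} N. Kopell, L. N. Howard, Target pattern and spiral solutions to
reaction-diffusion equations with more than one space dimension, Adv. in Appl.
Math. 2 (1981), 417--449.

\bibitem{LS} N. Li, A. Scheel, Anchored spirals in the driven curvature flow
approximation, arXiv:2312.07809.

\bibitem{MB} D. Margerit, D. Barkley, Cookbook asymptotics for spiral and
scroll waves in excitable media, Chaos 12 (2002), 636--649.

\bibitem{SS} B. Sandstede, A. Scheel, Spiral waves: linear and nonlinear
theory, Mem. Amer. Math. Soc. 285 (2023); arXiv:2002.10352.

\bibitem{Sch} A. Scheel, Bifurcation to spiral waves in reaction-diffusion
systems, SIAM J. Math. Anal. 29 (1998), 1399--1418.

\bibitem{SZ} P. Sternberg, K. Zumbrun, Connectivity of phase boundaries in
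strictly convex domains, Arch. Rational Mech. Anal. 141 (1998), 375--400.

\end{thebibliography}

\end{document}
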